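\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}

\title[Dynamics on type-preserving character varieties]{Mapping class group dynamics\\ on type-preserving character varieties}
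\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle Goldman's ergodicity conjecture for type-preserving representations in $\PSL(2,\RR)$ of surfaces of genus at least two with $n\geq1$ punctures. It holds on all non-Fuchsian components except $2n$. On these it fails, because they admit an equivariant map to a Teichm\"uller space. The main step, valid in every genus, answers Bowditch's question on simple closed curves for generic representations, which include all faithful ones. As an application we determine which components have a dense orbit in their real spectrum compactification.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $n\geq 1$ punctures and Euler characteristic $\chi\leq -2$, and let $G=\PSL(2,\RR)$. A representation $\pi_1(S)\to G$ is \emph{type-preserving} if it sends the loops around the punctures to parabolic elements. It has two discrete invariants: the relative Euler number $e$, and the vector $s\in\{\pm\}^n$ recording the conjugacy classes of these parabolic elements. Let $n_\pm$ be the number of entries of $s$ of each sign, and let $\Xi_{e,s}$ be the manifold of conjugacy classes of non-elementary representations with these invariants. For $g\geq1$, the components of the space of type-preserving representations correspond to the pairs $(e,s)$ with
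\begin{equation}\label{e.MW}
-|\chi|+n_+\leq e\leq |\chi|-n_-
\end{equation}
(see \cite{Mon,RY}). The pure mapping class group $\Mod(S)$ acts on $\Xi_{e,s}$ and preserves its symplectic volume.

If $|e|=|\chi|$, the component is \emph{Fuchsian}: it is a copy of Teichm\"uller space and the action is proper. Goldman's conjecture \cite{Go06}, in its version for punctured surfaces (see \cite{Yan,JR}), predicts that the action is ergodic on every other component. Our aim is to decide where this is true.

\subsection{Bowditch's question}
A type-preserving representation is \emph{totally hyperbolic} if it sends every non-peripheral essential simple closed curve to a hyperbolic element. Bowditch asked whether such a representation must be Fuchsian \cite[Question C]{Bow}. Yang found counterexamples on the four-punctured sphere \cite{Yan}. Ryu then showed, on every punctured surface, that almost every point of $2n$ non-Fuchsian components is totally hyperbolic \cite{Ryu}. These are the components with
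\[
e=|\chi|-1,\ n_-=1\qquad\text{or}\qquad e=1-|\chi|,\ n_+=1,
\]
and we call them \emph{exceptional}.

A representation is \emph{generic} if $\tr[A,B]\neq2$ whenever $A,B$ are the images of two generators of an essential embedded pair of pants. Faithful representations are generic, and non-generic totally hyperbolic representations form a null set (Lemma~\ref{l.null}).

\begin{thm}[See \S\ref{s.holo}]\label{t.A}
A generic totally hyperbolic representation is Fuchsian or lies in an exceptional component. In every other $\Xi_{e,s}$, almost every representation sends a non-peripheral essential simple closed curve to a non-hyperbolic element.
\end{thm}

\subsection{The exceptional components}
An exceptional component singles out one puncture, namely the one whose sign is opposite to that of $e$. Let $\ov S$ be the surface obtained by filling it in. For a non-peripheral essential simple closed curve $\bar c$ of $\ov S$, set
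\[
L_{\bar c}(\rho):=\inf\{\ell(\rho(\beta)):\ \beta\subset S\text{ is a simple closed curve isotopic to $\bar c$ in $\ov S$}\},
\]
where $\ell$ denotes the translation length.

\begin{thm}[See \S\ref{s.exc}]\label{t.B}
For every generic totally hyperbolic $\rho$ in an exceptional component, there is a unique point $\Pi(\rho)\in\Teich(\ov S)$ in which each $\bar c$ has length $L_{\bar c}(\rho)$. The map $\Pi$ is measurable and equivariant, and the preimage of every non-empty open set has positive measure. In particular the action of $\Mod(S)$ is not ergodic if $S$ is not the four-punctured sphere.
\end{thm}

For the four-punctured sphere $\Teich(\ov S)$ is a point, and the action is ergodic by \cite{Yan}.

\subsection{Ergodicity and the real spectrum compactification}
In genus at least two, Theorem~\ref{t.B} is the only obstruction to Goldman's conjecture.

\begin{thm}[See \S\ref{s.erg}]\label{t.C}
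Let $g\geq2$. The group $\Mod(S)$ acts ergodically on a component $\Xi_{e,s}$ if and only if this component is neither Fuchsian nor exceptional.
\end{thm}

When both inequalities in \eqref{e.MW} are strict, Joshi and Ryu \cite{JR} reduced ergodicity to Bowditch's question, and Theorem~\ref{t.A} supplies their hypothesis. We treat the case of equality directly.

Burger, Iozzi, Parreau and Pozzetti \cite{BIPP} study the action of outer automorphisms on the real spectrum compactification of a character variety. Unlike the length compactification \cite{Wol}, it keeps distinct components apart, so its dynamics can be studied one component at a time. The semialgebraic set $\Xi_{e,s}$ is open and dense in the compact space $(\Xi_{e,s})^{\rm RSp}_{\rm cl}$ of closed points of its real spectrum, and the action of $\Mod(S)$ extends to this space.

\begin{cor}\label{c.D}
Let $g\geq2$. Then $\Mod(S)$ has a dense orbit in $(\Xi_{e,s})^{\rm RSp}_{\rm cl}$ if and only if the component is neither Fuchsian nor exceptional. In that case the orbit of almost every representation accumulates at every boundary point.
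\end{cor}

\subsection{Perspectives}
We do not know whether genericity can be dropped from Theorem~\ref{t.A}, and we do not prove ergodicity in genus zero or one. Our arguments need a puncture. For closed surfaces we refer to March\'e--Wolff \cite{MW1,MW2}, who related the two problems and solved them in genus two, and to the recent work of Lin \cite{Lin} and Wan \cite{Wan}.

\subsection{Tools and techniques I: descent}
Suppose that a simple loop $\gamma$ has holonomy close to the identity while an adjacent subsurface has bounded holonomy. Then $\gamma$ behaves like a marked point, and can be pushed around the surface at almost no cost. If no push produces an elliptic curve, we show that the surrounding subsurface is Fuchsian in the limit, and that a further push brings $\gamma$ closer to the identity. This descent continues across long collars, and it can go on forever only in an exceptional component.

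The oriented trees used in \S\ref{s.exc} to identify the limit of the descent are modelled on Bowditch's study of Markoff maps \cite{Bow} and on Yang's trace reduction \cite{Yan}.

\subsection{Tools and techniques II: holomorphic limits}
If no loop degenerates in this way, we minimize the energy of equivariant maps over all nodal limits of the orbit and obtain holomorphic maps. Moving a branch point towards a cusp then shows that these maps are unbranched.

Minimizing energy over conformal structures goes back to Schoen--Yau \cite{SY} and Sacks--Uhlenbeck. Souto announced its use for closed surfaces of Euler number zero in 2014. Branched developing maps are central in \cite{DT,Lin,Wan}, and the movement of branch points comes from \cite{Tan,CDF}.

\subsection*{Structure of the paper}
After the preliminaries of \S\ref{s.prelim}, we study pushes in \S\ref{s.push} and carry out the descent in \S\ref{s.descent}. Theorems~\ref{t.A}, \ref{t.B} and \ref{t.C} are proved in \S\ref{s.holo}, \S\ref{s.exc} and \S\ref{s.erg} respectively.

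\section{Preliminaries}\label{s.prelim}

We regard punctures as boundary curves. A \emph{curve} is an essential simple closed curve, and it is \emph{interior} if it is not peripheral. A \emph{subsurface} is a component of $S$ cut along a possibly empty multicurve. Two of its boundary curves may thus coincide in $S$.

Given a sequence $(\rho_k)$ of representations, we pass to subsequences without comment, and we often write $\gamma$ for $\rho_k(\gamma)$. To \emph{twist} along a curve is to precompose $\rho_k$ with a power, depending on $k$, of the Dehn twist. We write $u\asymp v$ if $u/v$ stays in a compact subset of $(0,\infty)$.

\subsection{Isometries of the hyperbolic plane}
Let $\HH$ be the upper half-plane, with a base point $o$. Non-elliptic elements of $G$ are always lifted to matrices of trace at least $2$. For such a matrix $A$, put
\[
D(A)=A_{11}-A_{22},\qquad V_A(x)=-A_{21}x^2+D(A)x+A_{12}.
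\]
Then $V_A$ is the Killing field of the traceless part of $A$, its zeros are the fixed points of $A$, and
\[
\delta_A(x):=\sinh\tfrac12 d(x,Ax)=|V_A(x)|/(2\im x).
\]
If $\alpha={\rm diag}(e^{a/2},e^{-a/2})$, we have
\begin{gather}
\tr(\alpha^{\pm1}A)=\cosh\tfrac a2\,\tr A\pm\sinh\tfrac a2\, D(A),\label{e.tr}\\
4A_{12}A_{21}=(\tr A)^2-4-D(A)^2.\label{e.det}
\end{gather}
A non-zero nilpotent matrix $N$, and the parabolic element $1+N$, are \emph{positive} if $N$ is $G$-conjugate to the elementary matrix $E_{12}$, and \emph{negative} otherwise. Two nilpotents of the same sign satisfy $\tr(NN')\leq0$, with equality only if they are proportional.

\begin{lem}\label{l.collar}
Consider a sequence of hyperbolic elements $\alpha$ of length $a\to0$, and points $x$ with $\delta_\alpha(x)\asymp1$.
\begin{enumerate}
\item If $\delta_\alpha(x')\asymp1$ and $x,x'$ lie on the same side of the axis of $\alpha$, then $d(x',\alpha^mx)$ is bounded for suitable integers $m$.
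\item Let $A$ be non-elliptic with $\ell(A)\to0$. Suppose that $A$ fixes a point of the open arc of $\partial\HH$ on the side of $x$. Then for suitable $m$,
\[
\delta_A(\alpha^mx)=O\big(\ell(A)+|\tr(\alpha A)-\tr\alpha|\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Both points in (1) lie at distance $\log(1/a)+O(1)$ from the axis, and $\alpha$ moves them a bounded distance along equidistant curves. This gives (1).

For (2), let $\alpha$ be diagonal and let the fixed point be $t>0$, say. By (1) it suffices to estimate $\delta_A$ at $x'=t(1+ia)$. We have $|V_A'(t)|=2\sinh(\ell(A)/2)$ and $2A_{21}t=D(A)-V_A'(t)$. Expanding $V_A$ at $t$ gives $\delta_A(x')=O(\ell(A)+a|D(A)|)$, and we conclude by \eqref{e.tr}.
\end{proof}

\subsection{Euler numbers}
A representation of a subsurface $Y$ with non-elliptic boundary has a relative Euler number $e(Y)\in\mathbb Z$. We use the following properties \cite{Go88,BIW,Kas}.
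\begin{enumerate}
\item[(E1)] It is locally constant, additive under cutting along non-elliptic curves, and unchanged when a boundary curve with trivial holonomy is capped off.
\item[(E2)] We have $|e(Y)|\leq|\chi(Y)|$. Equality holds exactly when the representation is \emph{Fuchsian}, that is, the holonomy of a hyperbolic structure with cusps or geodesic boundary. We orient boundary loops so that the cusps are positive when $e(Y)=|\chi(Y)|$.
\item[(E3)] A pair of pants with boundary loops $\gamma\beta\alpha=1$ has $e=0$ if and only if this relation holds for the lifted matrices.
\item[(E4)] Send each boundary component of the universal cover equivariantly to a fixed point of its holonomy. If no triangle of an ideal triangulation degenerates, then $2e(Y)$ is the number of positively oriented triangles minus the number of negatively oriented ones.
\end{enumerate}
Conjugation by a reflection reverses all signs. We refer to this as \emph{symmetry}.

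\subsection{Totally hyperbolic representations}
Let $A,B$ be standard generators of a one-holed torus. Goldman proved that if $2<\tr[A,B]<18$, then some curve in the torus is not hyperbolic \cite{Go03}. Since $\chi\leq-2$, the boundary of a one-holed torus in $S$ is an interior curve. Totally hyperbolic representations and their limits therefore satisfy
\begin{equation}\label{e.torus}
\tr[A,B]\notin(-2,18).
\end{equation}
As $A$ and $B$ are not elliptic, the torus is then non-elementary. It also contains a hyperbolic interior curve, since $\tr[A,B]=2$ when $A,B,AB,AB^{-1}$ all have trace $\pm2$.

\begin{lem}\label{l.bers}
Let $(\rho_k)$ be generic and totally hyperbolic.
\begin{enumerate}
\item Multicurves of bounded $\rho_k$-length extend to pants decompositions of bounded $\rho_k$-length.
\item Suppose that a pants decomposition has bounded length, and that $\rho_k$ converges on a subsurface $Y$ made of its pants. Glue $Y$ to the adjacent pair of pants, or to itself, along a boundary curve $\beta$ with hyperbolic limit. After twisting along $\beta$, the sequence converges on the new subsurface.
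\end{enumerate}
\end{lem}

\begin{proof}
(1) We use folded surfaces, as in \cite{GKW}. Complete the multicurve to any pants decomposition and cut each pair of pants into two ideal triangles. Send their vertices to fixed points of the boundary holonomies, which are distinct by genericity. Pulling back the metric of $\HH$ gives a complete hyperbolic metric of finite area on $S$ and an equivariant $1$-Lipschitz map to $\HH$, isometric along the curves of the decomposition. Now apply Bers' theorem for surfaces with boundary \cite{Bus} to the complement of the multicurve.

(2) Diagonalize $\beta$, and let $y$ be a second boundary loop of the new pair of pants. By \eqref{e.tr} and \eqref{e.det}, the diagonal entries of $y$ and the product $y_{12}y_{21}$ are bounded. A conjugate of $y$ by a power of $\beta$ is thus bounded. For a self-gluing, the new generator conjugates two convergent hyperbolic sequences, so it is bounded modulo powers of $\beta$.
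\end{proof}

\begin{lem}\label{l.null}
Non-generic totally hyperbolic representations form a null set.
\end{lem}

\begin{proof}
Complete a reducible pair of pants to a pants decomposition. Its boundary lengths satisfy $a\pm b\pm c=0$, which is a non-trivial relation among the $3g-3+n$ interior lengths. Given these lengths, each pair of pants has finitely many representations up to conjugacy, and there are at most $3g-3+n$ gluing parameters. The set is thus covered by countably many analytic families of dimension less than $6g-6+2n=\dim\Xi_{e,s}$.
\end{proof}

\section{Pushing a boundary curve}\label{s.push}

In this section we show that a boundary curve whose holonomy becomes trivial forces a Fuchsian structure around it. Let $(\rho_k)$ be totally hyperbolic and converge on a subsurface $Y$ to a non-elementary representation $\tau$. Assume that $\tau(\gamma)=1$ for a boundary loop $\gamma$, and write
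\[
\rho_k(\gamma)=1+\eps\xi+o(\eps),\qquad \eps=\eps_k\to0^+.
\]
Here $\xi\in\mathfrak{sl}(2,\RR)$ is non-zero, and either hyperbolic or nilpotent. Let $\ov Y$ be obtained by capping off all boundary curves of $Y$ that $\tau$ kills.

Dragging the disc bounded by $\gamma$ along a loop $h$ gives a mapping class, which we call a \emph{push}. It acts on $\pi_1(Y)$ trivially modulo the normal closure of $\gamma$, and conjugates $\gamma$ by a lift of $h$. Precomposing with a fixed push therefore changes the image of each element by $O(\eps)$, preserves $\tau$, and replaces $\xi$ by $\Ad(\tau(h))\xi$.

\begin{prop}\label{p.sign}
Assume that $\tr(\xi N)>0$ for some positive nilpotent $N$ fixing a point of the limit set of $\tau$. Then for $\tau$:
\begin{enumerate}
\item every Fuchsian pair of pants in $\ov Y$ has $e=1$;
\item every pair of pants in $\ov Y$ with $e=0$ and a hyperbolic boundary curve has abelian holonomy.
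\end{enumerate}
\end{prop}

The limit set is infinite, so either the hypothesis or its mirror image holds. In particular (2) always holds.

\begin{proof}
Let $P'$ be a pair of pants with boundary loops $y,z$ and $\alpha^{-1}=(yz)^{-1}$. Isotope it off the capping discs, so that the disc of $\gamma$ lies just outside $\alpha$. The loops $\alpha^m\gamma\alpha^{-m}y$ and $\alpha^m\gamma\alpha^{-m}z$ represent curves in a four-holed sphere, so they are never elliptic.

Suppose first that $\tau(\alpha)$ is hyperbolic. Make $\alpha$ diagonal with $\infty$ attracting, and choose $m=O(\log(1/\eps))$ with $\eps e^{m\ell(\alpha)}\to\kappa\in(0,\infty)$. A fixed push changes $m\ell(\alpha)$ by $o(1)$. After it,
\[
\alpha^m\gamma\alpha^{-m}\to1-tE_{12},\qquad t=\kappa\tr\big(\xi\Ad(\tau(h))^{-1}N_0\big),
\]
where $N_0=-E_{21}$ is positive. The orbit of $N_0$ is dense among the positive nilpotents fixing a limit point. This is clear if $\tau$ has dense image. For discrete image it is the density theorem for horocycles based at conical limit points \cite[Chapter V]{Dal}. Hence the values of $t$ are dense in $(0,\infty)$.

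The limiting trace $\tr\tau(y)-t\,\tau(y)_{21}$ avoids $(-2,2)$, so $\tau(y)_{21}\leq0$. Using negative $m$ gives $\tau(y)_{12}\geq0$, and the same inequalities hold for $z$. If $e(P')=0$, then $z=y^{-1}\alpha$ as matrices, so corresponding off-diagonal entries of $y$ and $z$ have opposite signs. They must vanish, which proves (2). If $P'$ is Fuchsian, then $\tau(y)_{21}<0$. This says that $\tau(y)$ moves the limit point $\infty$ in the direction of a positive parabolic, so $e(P')=1$.

It remains to prove (1) when $P'$ has three cusps. Let $N_0$ be a positive nilpotent commuting with $\tau(\alpha)$. The orbit of its fixed point is dense in the limit set, so after a push $\tr(\xi N_0)>0$. Fix a small $\eta>0$, and take the least $m\geq0$ with $\eps\|\alpha^m\|^2\geq\eta$. Then $\sqrt\eps\,\alpha^m$ converges to a singular matrix commuting with $\tau(\alpha)$, that is to $\kappa N_0$ with $\kappa^2\asymp\eta$. It follows that
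\[
\alpha^m\gamma\alpha^{-m}\to 1-\kappa^2\tr(\xi N_0)N_0.
\]
If $\tau(y)$ were negative, its product with this small negative parabolic would be elliptic. So $\tau(y)$ is positive and $e(P')=1$.
\end{proof}

\begin{cor}\label{c.fuchs}
Assume that the boundary curves of $\ov Y$ are parabolic for $\tau$. Assume also that $\ov Y$ has a pants decomposition with hyperbolic interior curves, one of whose pants has $e=1$. Then $\tau$ is Fuchsian on $\ov Y$ with positive Euler number, and $\xi$ is a negative nilpotent.
\end{cor}

\begin{proof}
By symmetry, the pair of pants with $e=1$ rules out the mirror image of the hypothesis of Proposition~\ref{p.sign}. So the hypothesis itself holds.

Suppose that a Fuchsian pair of pants $P_1$ is adjacent to a non-Fuchsian one $P_2$. Then $P_2$ is abelian, and its three boundary curves are hyperbolic. Decompose the four-holed sphere $P_1\cup P_2$ along another curve. Each new pair of pants contains one boundary curve from $P_1$ and one from $P_2$. It is thus non-abelian with a hyperbolic boundary curve, and has $e=1$. This contradicts $e(P_1\cup P_2)=1$.

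Hence all pants have $e=1$, the representation $\tau$ is Fuchsian, and its limit set is $\partial\HH$. So $\tr(\xi N)\geq0$ for all positive $N$. As $\xi$ is not elliptic, it is a negative nilpotent.
\end{proof}

\section{Frames and descent}\label{s.descent}

Throughout this section and the next, $\rho$ is generic and totally hyperbolic, and sequences $(\rho_k)$ lie in its orbit under $\Mod(S)$ and conjugation. We describe a way in which the orbit can degenerate, and show that it only occurs in exceptional components.

\subsection{Thin pairs of pants}
Let $P$ be a pair of pants with boundary loops $\gamma\beta\alpha=1$, of lengths $c,b,a$ respectively. It is \emph{thin} for $(\rho_k)$ if $e(P)=0$ and $a,b,c\to0$. By \eqref{e.torus}, its boundary curves are then distinct in $S$.

\begin{lem}\label{l.thin}
Let $P$ be thin with $a\geq b,c$. Let $P'$ be glued to $P$ along $\alpha$ in a pants decomposition of bounded length. Then $P'$ is Fuchsian for large $k$. Moreover each open arc between the fixed points of $\alpha$ contains a fixed point of $\gamma$ or of $\beta$.
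\end{lem}

\begin{proof}
Let $\alpha={\rm diag}(e^{a/2},e^{-a/2})$. By \eqref{e.tr},
\[
D(\gamma)/a\to-\theta_\gamma,\qquad D(\beta)/a\to-\theta_\beta,\qquad
\theta_\gamma=1-\theta_\beta=\lim\frac{a^2+c^2-b^2}{2a^2}\in[0,1].
\]
Since $\beta=(\alpha\gamma)^{-1}$, we have $\beta_{12}=-e^{a/2}\gamma_{12}$ and $\beta_{21}=-e^{-a/2}\gamma_{21}$. These entries are non-zero by genericity. Equations \eqref{e.tr} and \eqref{e.det} then give $D(\gamma),D(\beta)<0$. The fixed points of a matrix $A$ have sum $D(A)/A_{21}$, and this has opposite signs for $\gamma$ and $\beta$. The second assertion follows.

Suppose that $e(P')=0$. Write $\alpha=yz$ with $y,z$ boundary loops of $P'$, and let $u,v\geq2$ be the limits of their traces. By \eqref{e.tr}, $aD(y)\to2(u-v)$. For $w\in\{\gamma,\beta\}$, the curve $w\alpha^my\alpha^{-m}$ has trace $f_w(ma)$, where
\[
f_w(t)=A_w+B_we^t+C_we^{-t},\qquad B_w=w_{21}y_{12},\quad C_w=w_{12}y_{21},
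\]
and
\[
A_w=\tfrac12\big(\tr w\tr y+D(w)D(y)\big)\to u+\theta_w(v-u).
\]
The product $q=B_wC_w$ is non-zero and does not depend on $w$. By \eqref{e.det} it is bounded, and for both values of $w$,
\[
4q\leq\tfrac14D(w)^2D(y)^2+o(1)=\theta_w^2(u-v)^2+o(1).
\]
If $q<0$, then $f_\gamma$ has a zero. If $q>0$, choose $w$ with $B_w,C_w<0$. Then
\[
\max f_w=A_w-2\sqrt q\geq\min(u,v)-o(1)>0,
\]
so $f_w$ has a zero. Finally $(f_w')^2=(f_w-A_w)^2-4q$ is bounded where $|f_w|\leq2$. As $a\to0$, some $f_w(ma)$ lies in $(-2,2)$, a contradiction.
\end{proof}

\subsection{Frames}
If $y,z$ are boundary loops generating a Fuchsian pair of pants, we call the minimum point of $\delta_y^2+\delta_z^2$ their \emph{center}. Such pairs with center $o$ and bounded boundary lengths form a compact set.

\begin{defn}
A \emph{frame} $F$ for $\rho$ consists of:
\begin{itemize}
\item a pants decomposition $\calD$ of $S$;
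\item two of its pants $P\neq P'$, glued along a curve $\alpha$, with $P'$ Fuchsian;
\item boundary loops $\gamma\beta\alpha=1$ of $P$ and $yz=\alpha$ of $P'$.
\end{itemize}
Its \emph{size} is $\eps(F)=\delta_\gamma(x)$, where $x$ is the center of $y,z$. We let $T(F)$ be the largest trace of a curve of $\calD$. We let $\lambda(F)$ be the least length of an interior curve of $\calD$ other than $\alpha$, or $1$ if there is none. We say that $\rho$ \emph{collapses} if it has a sequence of frames with $T$ bounded and $\eps\to0$.
\end{defn}

\begin{lem}\label{l.thincollapse}
If some sequence $(\rho_k)$ has a thin pair of pants, then $\rho$ collapses.
\end{lem}

\begin{proof}
Lemmas~\ref{l.bers} and \ref{l.thin} give a bounded Fuchsian $P'$ adjacent to the longest boundary curve $\alpha$. Its center satisfies $\delta_\alpha\asymp1$, and one of the other two boundary loops has a fixed point on the same side of the axis. Take this loop as $\gamma$, and twist along $\alpha$ as in Lemma~\ref{l.collar}(2).
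\end{proof}

\begin{prop}\label{p.descent}
Consider a sequence of frames $F$ with $T(F)$ bounded and $\eps=\eps(F)\to0$. Along a subsequence there are frames $F'$, with the same curve $\gamma$, such that
\[
\eps(F')\leq\eps/4,\qquad T(F')\leq T(F)+O(\eps),\qquad \lambda(F')\geq(1-O(\eps))\lambda(F).
\]
\end{prop}

\begin{proof}
Up to $\Mod(S)$ we may fix the topological data and let $\rho_k$ vary. Conjugate the center to $o$. Then $\rho_k$ converges on $P\cup P'$ and $\gamma\to1$. By symmetry assume $e(P')=1$.

Cut $S$ along the curves of $\calD$, other than $\alpha$, whose length tends to $0$. Let $Y$ be the component containing $P\cup P'$. By Lemma~\ref{l.bers}(2), we may assume that $\rho_k$ converges on $Y$ to some $\tau$. Each pair of pants of $Y$ has at most one boundary curve killed by $\tau$, and capping it off leaves an annulus. Thus $\calD$ induces a pants decomposition of $\ov Y$ with hyperbolic interior curves. By Corollary~\ref{c.fuchs}, $\tau$ is Fuchsian of finite area on $\ov Y$ with positive cusps, and $\xi$ is a negative nilpotent. Let $\zeta\in\partial\HH$ be the fixed point of $\xi$.

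\smallskip\noindent\emph{Case 1: $\zeta$ is a conical limit point of $\tau$.} Then $\Ad(\tau(h))\xi$ is as small as we like for suitable $h$. Let $F'$ be the image of $F$ under the corresponding push. Traces change by $O(\eps)$. Apart from $\alpha$, only curves of length bounded below are affected, so the estimates hold.

\smallskip
If $\zeta$ is not conical, it is fixed by a cusp of $\ov Y$. Dragging the disc of $\gamma$ along the corresponding path gives a pair of pants $P_1\subset Y$ with boundary loops $\gamma\beta_1\alpha_1=1$. Here $\beta_1\subset\partial Y$, and $\tau(\beta_1)$ is a positive parabolic fixing $\zeta$. Then $P_1$ is thin, and since $\tr(\xi\tau(\beta_1))=0$ and $\xi$ is nilpotent,
\begin{equation}\label{e.small}
\ell(\gamma)+|\tr\alpha_1-\tr\beta_1|=o(\eps).
\end{equation}

\smallskip\noindent\emph{Case 2: $\gamma$ has a fixed point on the same side of the axis of $\alpha_1$ as $o$.} Twist along $\alpha_1$, keeping the representation of $Y\setminus P_1$ fixed. By Lemma~\ref{l.collar}(2) and \eqref{e.small}, we can achieve $\gamma=1+o(\eps)$. The group $\pi_1(Y)$ is generated by $\gamma$ and $\pi_1(Y\setminus P_1)$, so the representation of $Y$ has changed by $O(\eps)$. We conclude as in Case 1.

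\smallskip\noindent\emph{Case 3: the fixed points of $\gamma$ lie on the other side.} We now cross the collar of $\beta_1$. Use coordinates, possibly reversing the orientation, in which $\alpha_1$ is $x\mapsto e^ax$ and $\operatorname{Re}o=-1$. Then $\im o\asymp a$, and $V_\gamma(x)=-r(x-t)(x-t')$ with $t,t'>0$.

The nilpotents $\xi$ and $\tau(\alpha_1)-1$ are both negative and fix $\zeta$. So the angle between $V_\gamma(o)$ and $V_{\alpha_1}(o)$ tends to $0$, which gives $r>0$. Therefore
\[
0<D(\gamma)=r(t+t')\leq|V_\gamma(o)|=O(\eps a),\qquad
2\sinh\tfrac12\ell(\gamma)=r|t-t'|=O(\eps a).
\]
By \eqref{e.tr}, $a<\ell(\beta_1)\leq(1+O(\eps))a$. Thus $\beta_1$ is the longest boundary curve of $P_1$. In particular it is not a puncture.

The polynomial $V_{\alpha_1\gamma}$ has negative leading and constant coefficients, and it is positive at $t$ and $t'$. So $\beta_1$ has two positive fixed points, and its axis separates $o$ from $t$ and $t'$.

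Let $\calD_1$ be a pants decomposition containing $P_1$ which agrees with $\calD$ outside $Y$, and inside $Y$ once $\gamma$ is capped off. Its traces are within $O(\eps)$ of those of $\calD$. By Lemma~\ref{l.thin}, the pair of pants $P_1'$ on the other side of $\beta_1$ is Fuchsian. Let $x'$ be its center.

Suppose that $x'$ and $o$ lie on the same side of the axis of $\beta_1$. By Lemma~\ref{l.collar}(1), after twisting along $\beta_1$ the sequence converges on $P_1\cup P_1'$, with the same $\xi$. The boundary loop $\beta_1^{-1}$ of $P_1'$ has a negative parabolic limit, so $e(P_1')=-1$. This contradicts Proposition~\ref{p.sign}.

Hence $x'$ lies on the side of $t$ and $t'$. By Lemma~\ref{l.collar}(2) and \eqref{e.small}, a twist along $\beta_1$ makes $(\calD_1,P_1,P_1')$ a frame $F'$ of size $o(\eps)$. Among the short curves defining $\lambda$, the only change is that $\alpha_1$ replaces $\beta_1$. Their lengths have ratio $1+O(\eps)$.
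\end{proof}

\begin{cor}\label{c.collapse}
If $\rho$ collapses, it lies in an exceptional component, and its orbit accumulates at a Fuchsian representation of $\ov S$.
\end{cor}

\begin{proof}
Fix $L$. Arguing by contradiction, Proposition~\ref{p.descent} shows that every frame with $T\leq L$ and sufficiently small size $\eps$ has a successor with
\[
\eps(F')\leq\eps/4,\qquad T(F')\leq T(F)+\sqrt\eps,\qquad\lambda(F')\geq(1-\sqrt\eps)\lambda(F).
\]
The errors are summable. Iterating, we obtain frames with a fixed curve $\gamma$, with $\eps\to0$, with $T$ bounded and with $\lambda$ bounded below. Since $\eps\geq\sinh(\ell(\gamma)/2)$, the curve $\gamma$ is a puncture.

Apply the first two paragraphs of the previous proof to these frames. Now $Y=S$, and up to symmetry $e=|\chi(\ov Y)|$. By Corollary~\ref{c.fuchs}, the punctures killed by $\tau$ are negative and the others are positive. If two punctures were killed, a curve surrounding both would have trace $2+\tr(NN')\in(-2,2]$, with $N,N'$ small negative nilpotents. So only $\gamma$ is killed, $n_-=1$ and $e=|\chi|-1$.
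\end{proof}

\section{Holomorphic limits and the proof of Theorem \ref{t.A}}\label{s.holo}

In this section we assume that $\rho$ does not collapse, and prove that it is Fuchsian. Together with Corollary~\ref{c.collapse} and Lemma~\ref{l.null}, this proves Theorem~\ref{t.A}.

\subsection{Nodal limits}

\begin{lem}\label{l.parab}
Suppose that $\rho_k$ converges to $\tau$ on a subsurface $Y$ whose boundary lengths tend to $0$. Then $\tau$ is non-elementary and all boundary curves of $Y$ are parabolic for $\tau$.
\end{lem}

\begin{proof}
By Lemma~\ref{l.thincollapse}, no pair of pants is thin. If $Y$ has positive genus, $\tau$ is non-elementary by \eqref{e.torus}. If $Y$ is planar and $\tau$ is elementary, its image is unipotent and every pair of pants in $Y$ is thin. So $\tau$ is non-elementary.

Suppose that $\tau$ kills a boundary loop $\gamma$. Together with any other boundary curve, $\gamma$ would bound a thin pair of pants. So $\gamma$ is the whole boundary. Since $-1$ is not a commutator in $\SL(2,\RR)$, \eqref{e.torus} shows that $Y$ has genus at least two.

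Take a one-holed torus in $Y$ and cut it along a curve that is hyperbolic for $\tau$. The resulting pair of pants $P'$ is not abelian, so it is Fuchsian by Proposition~\ref{p.sign}(2). Let $P$ be a pair of pants bounded by $\gamma$ and by the boundary of the torus. Lemma~\ref{l.bers}(1) completes $P,P'$ to frames with $T$ bounded and $\eps\to0$, a contradiction.
\end{proof}

\begin{defn}
A \emph{nodal limit} is a multicurve $\sigma$, possibly empty, together with a representation $\tau_Y$ of each component $Y$ of $S\setminus\sigma$. We require a single sequence $(\rho_k)$ along which the length of $\sigma$ tends to $0$ and each restriction to $Y$ converges, up to conjugacy, to $\tau_Y$.

A \emph{nodal map} consists of a nodal limit and, for each $Y$, a punctured Riemann surface structure and a locally Lipschitz $\tau_Y$-equivariant map $f_Y\colon\widetilde Y\to\HH$. Its \emph{energy} is $\sum_Y\frac12\int_Y|df_Y|^2$.
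\end{defn}

The folded surface of Lemma~\ref{l.bers} is a nodal map of finite energy. Since $\tau_Y$ is non-elementary, any $f_Y$ of finite energy can be replaced by an equivariant harmonic map of no greater energy \cite{Cor}.

\begin{lem}\label{l.compact}
Up to $\Mod(S)$ and conjugation, a sequence of harmonic nodal maps of bounded energy subconverges, smoothly on compact sets, to a harmonic nodal map. The multicurve may grow. The energy of the limit is at most the lower limit of the energies.
\end{lem}

\begin{proof}
Fix $\sigma$ and take a Deligne--Mumford limit of the Riemann surfaces. An annulus of modulus $M$ around a curve of translation length $\ell$ carries energy at least $\ell^2M/2$. So the pinched curves have translation length tending to $0$.

By the Bochner formula, harmonic maps to $\HH$ of bounded energy have locally bounded gradient. On each limiting component, normalize the image of a base point. The maps, and hence the representations, then subconverge. A diagonal sequence shows that we obtain a nodal limit, and Fatou's lemma gives the last assertion.
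\end{proof}

\subsection{Minimizing the energy}
We first describe a holomorphic $f=f_Y$ near a cusp. Identify $\widetilde Y$ with $\HH$, and normalize so that the boundary loop acts by $x\mapsto x+1$ and $f(x+1)=f(x)\pm1$. The formula
\begin{equation}\label{e.cusp}
\Phi(e^{2\pi ix})=e^{2\pi if(x)}
\end{equation}
defines a bounded holomorphic function on the punctured disc, of winding number $\pm1$. So the sign is $+$, and $\Phi$ has a simple zero at $0$. Thus the cusp is positive, and $f$ maps a neighborhood of it bijectively onto a horoball. The same holds for antiholomorphic maps, with negative cusps.

\begin{prop}\label{p.holo}
There is a nodal map whose components are all holomorphic or all antiholomorphic.
\end{prop}

\begin{proof}
By Lemma~\ref{l.compact}, some harmonic nodal map has least energy. Varying the conformal structures on compact sets shows that its Hopf differentials vanish. Being real analytic, each $f_Y$ is holomorphic or antiholomorphic.

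Suppose that both types occur. Then some curve $\beta\subset\sigma$ lies between a holomorphic component $Y_1$ and an antiholomorphic component $Y_2$. These induce opposite orientations on $\beta$, so the limits of the oriented loop $\beta$ in $\tau_{Y_1}$ and $\tau_{Y_2}$ have the same sign.

For $\rho_k$, the base points from which these two limits are taken satisfy $\delta_\beta\asymp1$. The sign of the limit tells on which side of the oriented axis each of them lies, so they lie on the same side. By Lemma~\ref{l.collar}(1), after twisting along $\beta$ the sequence converges on $Y_1\cup_\beta Y_2$. This gives a nodal limit with multicurve $\sigma\setminus\beta$.

For this limit, $f_{Y_1}$ and $f_{Y_2}$ map neighborhoods of the two cusps bijectively onto one small horoball. Remove both neighborhoods, and glue the two boundary circles by identifying points with the same image. The gluing is real analytic, so it produces a Riemann surface with an equivariant Lipschitz map. We have obtained a nodal map of smaller energy, a contradiction.
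\end{proof}

\begin{prop}
The representation $\rho$ is Fuchsian.
\end{prop}

\begin{proof}
By symmetry we may assume that holomorphic nodal maps exist. Consider those whose multicurve has the largest number of components. Their energy is their area, which is at most $2\pi|\chi|$ by the Schwarz lemma. By Lemma~\ref{l.compact} and maximality, every sequence of them subconverges without new nodes.

Normalize at a cusp as in \eqref{e.cusp}. The \emph{height} of the cusp is the least $H\geq0$ such that the local inverse of $f$ continues to a holomorphic map $j\colon\{\im>H\}\to\widetilde Y$. If $H=0$, the Schwarz lemma shows that $f$ is biholomorphic, so $e(Y)=|\chi(Y)|$.

Suppose that $\rho$ is not Fuchsian. Since $n\geq1$, every component has a cusp, and by (E1) some cusp has positive height. Along a convergent sequence the functions $\Phi$ converge locally uniformly, so by Rouch\'e's theorem the height is upper semicontinuous. We may therefore choose a nodal map and a cusp of maximal height $H>0$.

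The branched metric pulled back by $f$ is complete, so $j$ extends continuously to $\{\im\geq H\}$. Some point $j(w)$ with $\im w=H$ is critical for $f$, for otherwise $j$ would continue further. Let $U\subset Y$ be a small metric disc around this point. We choose it so that the proper ray $t\mapsto j(w+it)$, projected to $Y$, meets $U$ only in an initial segment.

The map $f$ presents a lift of $U$ as a cyclic cover of a disc, branched over $w$. Replace it equivariantly by the cover of the same degree branched over $w+i\eta$, with $\eta>0$ small. The two covers agree near the boundary, so this gives a new holomorphic nodal map with the same representations. Following its inverse down the vertical line from the cusp, we reach a critical point over $w+i\eta$. The new height is at least $H+\eta$, a contradiction.
\end{proof}

\section{The exceptional components}\label{s.exc}

In this section we prove Theorem~\ref{t.B} by showing that the limit of the descent does not depend on any choice. By symmetry let $e=|\chi|-1$, with negative puncture $\gamma$. Let $\calR$ be the set of generic totally hyperbolic representations with these invariants.

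\subsection{The tree of lifts of a curve}
Fix an interior curve $\bar c$ of $\ov S$. The curves of $S$ isotopic to $\bar c$ in $\ov S$ are the vertices of a tree, in which two are adjacent if they bound a pair of pants with $\gamma$. Equivariantly for pushes, this is the tree dual to the lifts of $\bar c$ to the universal cover of $\ov S$ \cite[Theorem 7.1]{KLS}.

Let $\rho\in\calR$ and normalize $\rho(\gamma)$ to $x\mapsto x-1$. By (E1) and (E2), every subsurface $W$ containing $\gamma$ has $e(W)=|\chi(W)|-1$. So the pair of pants of an edge has $e=0$. Its two interior curves have traces $\tr\beta$ and $\tr\beta-\beta_{21}$, which differ by genericity. We orient each edge towards the shorter curve.

\begin{lem}\label{l.tree}
Each vertex has at most one outgoing edge. If it has one, there is no sequence of pushes $\phi_j$ fixing this vertex such that $\rho\circ\phi_j$ converges, up to conjugacy, to a Fuchsian representation of $\ov S$.
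\end{lem}

\begin{proof}
Cut $S$ along the given curve $\beta$, and let $W$ be the component containing $\gamma$. Choose fixed points of the boundary holonomies as in (E4). By genericity no triangle degenerates, so every ideal triangulation of $W$ has exactly one negative triangle. A corner at $\gamma$ develops to a triangle $(\infty,x,x')$, and we call $x'-x$ its \emph{width}. The width has the sign of the triangle, and the widths around $\gamma$ add up to $-1$.

Fill in $\gamma$ and fix an ideal triangulation of the resulting surface. Let $\Delta$ be its lift to the universal cover. Through pushes, each triangle of $\Delta$ specifies a position of $\gamma$. Joining $\gamma$ to the three vertices gives a triangulation of $W$ with three corners at $\gamma$, exactly one of which is negative.

An edge of $\Delta$ likewise gives two arcs from $\gamma$ and two corners. If $\gamma$ moves from a triangle to one of its sides, the corner facing that side is kept and the other two merge. Doubling the edge completes the two arcs to a triangulation of $W$, so exactly one of the two corners is negative. Coorient the edge towards its negative corner, and label it by the width of its positive corner.

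Each triangle of $\Delta$ now has exactly one outgoing side, whose label is the sum of the other two labels. Hence all forward paths in the dual tree of $\Delta$ eventually merge, and labels increase along them.

An edge of the tree of lifts at $\beta$ is an arc from $\gamma$ to $\beta$, that is, a vertex $v$ of $\Delta$. Suppose that it is outgoing, and put $t=\tr\beta$ and $r=\beta_{21}>0$. The fixed points of $\beta$ are $(D(\beta)\pm\sqrt{t^2-4})/2r$. For $\alpha^{-1}=\gamma\beta$ or $\beta\gamma$, the entry $r$ is unchanged, $t$ becomes $t-r$, and $D$ changes by $\mp r$. Since
\[
\sqrt{t^2-4}-\sqrt{(t-r)^2-4}>r,
\]
both fixed points of $\alpha$ lie strictly between those of $\beta$. They are thus on the same side of the point $x_v\in\RR$ assigned to $v$.

The edges of $\Delta$ at $v$ form a bi-infinite fan, which is shifted by the Dehn twist along $\alpha$. Their other endpoints develop to finitely many sequences of the form $\alpha^mx$ or $\alpha^mw\alpha^{-m}x_v$. The second form occurs for arcs returning to $\beta$. By genericity, these sequences converge to the two fixed points of $\alpha$ as $m\to\pm\infty$.

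So at both ends of the fan the edges are cooriented in the same direction, and the labels are bounded. One end of the fan is therefore a forward path. Since all forward paths merge, $v$ is unique and all labels of $\Delta$ are bounded.

Finally, suppose that $\rho\circ\phi_j$ converges as in the statement. The three vertices of a fixed triangle then converge to distinct points, while the holonomy of $\gamma$ tends to $1$. In our normalization the widths of its corners tend to infinity in absolute value, so the labels are unbounded.
\end{proof}

Consequently any two maximal forward paths in the tree of lifts merge, and $L_{\bar c}(\rho)$ is the limit of the lengths along any of them.

\subsection{Proof of Theorem \ref{t.B}}

\begin{prop}\label{p.local}
Let $\tau$ be a Fuchsian representation of $\ov S$ with cusps and with positive Euler number. If $\rho\in\calR$ is close enough to $\tau$, there are pushes $\psi_j$ such that $\rho\circ\psi_j$ converges to a Fuchsian representation $\tau'$ of $\ov S$, and $L_{\bar c}(\rho)=\ell(\tau'(\bar c))$. Moreover $\tau'\to\tau$ as $\rho\to\tau$.
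\end{prop}

\begin{proof}
Fix an edge $E$ of the tree of lifts, and put $\eps(\rho)=\delta_{\rho(\gamma)}(o)$. We claim that every $\rho\in\calR$ near $\tau$ admits a push $\phi$ such that
\begin{equation}\label{e.step}
\eps(\rho\circ\phi)\leq\eps(\rho)/4,\qquad d(\rho\circ\phi,\rho)\leq\sqrt{\eps(\rho)},
\end{equation}
and the head of $\phi E$ lies on the forward path from the head of $E$.

It suffices to find $\phi$ along a subsequence of any sequence $\rho_k\to\tau$. By Corollary~\ref{c.fuchs}, $\xi$ is a negative nilpotent. Let $\zeta$ be its fixed point. Identify the edges of the tree with the axes of the conjugates of $\tau(\bar c)$, and the vertices with the complementary regions.

Across the axis of $\tau(\beta)$, the trace changes by $\eps\tr(\xi\tau(\beta))+o(\eps)$. The sign of the main term depends only on the side of the axis containing $\zeta$. So the edges whose axes do not end at $\zeta$ eventually point either all towards $\zeta$ or all away from it. Lemma~\ref{l.tree} excludes the second possibility. There are three cases.

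If $\zeta$ is an endpoint of the axis $E$, we push along a suitable power of the corresponding loop. This fixes $E$ and contracts $\xi$.

If $\zeta$ is another conical point, take a ray to $\zeta$ from the head of $E$. It crosses the regions along the forward path. Choose a distant point of the ray lying over a fixed compact part of $\ov S$, and let $R$ be its region. Push to a nearby point of the orbit of $o$, chosen so that $\phi E$ is adjacent to $R$. This contracts $\xi$ as much as we like, and the head of $\phi E$ is $R$ or its successor.

If $\zeta$ is parabolic, the ray ends in a region $R$. Push so that $\phi E$ is adjacent to $R$, and then twist as in Case 2 of Proposition~\ref{p.descent}. Case 3 cannot occur, because the cusp is a puncture of $S$. The twist is a push around that cusp, and it fixes $R$. This proves the claim.

By \eqref{e.step} the claim can be iterated. It gives pushes $\psi_j$ such that $\rho\circ\psi_j$ converges to some $\tau'$ within $2\sqrt{\eps(\rho)}$ of $\rho$. We have $\tau'(\gamma)=1$, and $\tau'$ is Fuchsian on $\ov S$ by (E1) and (E2).

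The heads of the edges $\psi_jE$ advance along a forward path, and their lengths tend to $\ell(\tau'(\bar c))$. If they stop at a vertex, this vertex has no outgoing edge, by the second part of Lemma~\ref{l.tree}. Whether they stop or not, the limit of their lengths is $L_{\bar c}(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.B}]
We may assume that $\ov S$ has an interior curve. Let $\rho\in\calR$. By \S\ref{s.holo} it collapses, so its orbit accumulates at a Fuchsian representation of $\ov S$. Pushes form a normal subgroup of $\Mod(S)$. Proposition~\ref{p.local} therefore gives pushes $\psi_j$ such that $\rho\circ\psi_j$ converges, up to conjugacy, to a Fuchsian representation $\tau$ of $\ov S$.

For every $\bar c$, the function $L_{\bar c}$ is invariant under pushes. The same proposition gives
\[
L_{\bar c}(\rho)=\lim_jL_{\bar c}(\rho\circ\psi_j)=\ell(\tau(\bar c)).
\]
Finitely many lengths of curves embed $\Teich(\ov S)$ in a Euclidean space. So $\Pi(\rho):=[\tau]$ is well defined, measurable and equivariant, and $\Pi(\rho)\to[\tau]$ whenever $\rho\to\tau$.

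On representations whose other punctures are parabolic, the map $\rho\mapsto\rho(\gamma)$ is a submersion at every non-elementary point. Every $\tau$ is therefore a limit of points of the exceptional component. Since $\calR$ has full measure, by \cite{Ryu} and Lemma~\ref{l.null}, every non-empty open set has a preimage of positive measure. The systole of $\Pi(\rho)$ is then an invariant function that is not essentially constant.
\end{proof}

\section{Ergodicity}\label{s.erg}

In this section $g\geq2$, and we prove Theorem~\ref{t.C} and Corollary~\ref{c.D}. The action is not ergodic on Fuchsian or exceptional components. When both inequalities in \eqref{e.MW} are strict, the action is ergodic provided that almost every representation has a non-hyperbolic interior curve \cite{JR}. This holds by Theorem~\ref{t.A}.

By symmetry it remains to treat the case
\[
e=|\chi|-n_-,\qquad n_-\geq2.
\]
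For a pair of pants $P$ bounded by two negative punctures $\gamma_1,\gamma_2$ and a curve $\alpha$, let $\calE_P\subset\Xi_{e,s}$ be the open set where $\alpha$ is elliptic.

\subsection{The elliptic locus}
The Euler number extends to an additive real invariant for arbitrary boundary holonomy \cite{BIW}. Define $\theta\colon G\to[0,1]$ to be $0$ on hyperbolic and positive parabolic elements, and $1$ on negative parabolic elements and on the identity. On elliptic elements, let it be the rotation angle divided by $2\pi$, normalized to tend to $0$ near positive parabolics. The number
\[
\operatorname{def}(Y)=|\chi(Y)|-e(Y)-\sum_{\beta\subset\partial Y}\theta(\beta)
\]
is an integer. Mondello proved the following \cite{Mon}: for given boundary conjugacy classes and given $e(Y)>0$, representations exist if and only if $\operatorname{def}(Y)$ is a non-negative integer, and they then form a connected space.

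\begin{lem}\label{l.ell}
The union of the sets $\calE_P$ is connected and has full measure. Non-separating curves and boundaries of one-holed tori are hyperbolic at every point of $\Xi_{e,s}$.
\end{lem}

\begin{proof}
We have $\operatorname{def}(S)=0$. Cutting along a non-hyperbolic curve lowers the total by at least $1$, so it produces a component $Y$ with $\operatorname{def}(Y)\leq-1$. Any such $Y$ has $e(Y)\leq0$, and therefore
\begin{equation}\label{e.def}
2\operatorname{genus}(Y)+\sum_{\beta\subset\partial Y}(1-\theta(\beta))\leq1.
\end{equation}
This proves the second assertion. It also shows that a non-hyperbolic interior curve bounds a disc with at most one positive puncture.

Take a Fuchsian representation of the surface with all negative punctures filled in, and perturb it so that these punctures get small negative parabolics in general position. A curve bounding such a disc then has trace different from $\pm2$. By analyticity this holds almost everywhere. The same perturbations show that any two of the sets $\calE_P$ meet.

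By Theorem~\ref{t.A}, almost every representation thus has an elliptic curve and no interior curve of trace $\pm2$. By \eqref{e.def}, the corresponding $Y$ contains only negative punctures. Let $P\subset Y$ contain two of them. Its third boundary curve has trace $\tr(\gamma_1\gamma_2)\leq2$. If that curve were hyperbolic, we would have $e(P)=-1$ and $\operatorname{def}(P)=0$. Then $\operatorname{def}(Y\setminus P)\leq-1$, although $Y\setminus P$ violates \eqref{e.def}. So the representation lies in $\calE_P$.

Finally, $\tr(\gamma_1\gamma_2)\colon\calE_P\to(-2,2)$ is a submersion, since its Hamiltonian flow is a non-trivial twist. Its value determines the representation of $P$. As $e(S\setminus P)>0$, Mondello's theorem shows that all fibers are non-empty and connected. Hence $\calE_P$ is connected.
\end{proof}

\subsection{Local ergodicity}
Call a point of $\Xi_{e,s}$ \emph{good} if every invariant measurable function is almost everywhere constant near it. We use the method of Goldman--Xia \cite{GX} and March\'e--Wolff \cite{MW1}. Where a curve is elliptic, the Hamiltonian flow of its trace rotates one side of the curve, and the Dehn twist is an irrational rotation of almost every orbit. Invariant functions are therefore invariant under this flow. So goodness propagates along these circles. Moreover a point is good if the traces of its elliptic curves have differentials spanning the cotangent space.

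\begin{lem}\label{l.good}
Suppose that $\rho_k\in\calE_P$ converges in $\Xi_{e,s}$ to a point where $\gamma_1$ and $\gamma_2$ have the same fixed point. Then $\rho_k$ is good for large $k$.
\end{lem}

\begin{proof}
The limit of $\alpha$ is parabolic. Keeping the representation of $S\setminus P$ fixed, rotate $P$ so that $\gamma_1=1+\eps\xi$, where $\xi$ is a fixed negative nilpotent not commuting with this limit. Since $\tr(\alpha\gamma_1)=2$, we get $\eps\to0$. The new sequence converges to a non-elementary $\tau$ with $\tau(\gamma_1)=1$ and $\tau(\gamma_2)=1+N$, where $N$ is negative.

Near $\tau$, type-preserving representations are parametrized by the pairs consisting of a representation killing $\gamma_1$ and the nilpotent $\eps\xi$. Let $\alpha_h$ be the image of $\alpha$ under the push of $\gamma_1$ along $h$. As $\eps\to0$, the function $(\tr\alpha_h-2)/\eps$ converges in the $C^1$ topology to
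\[
t_h(\tau,\xi)=\tr\big(N\Ad(\tau(h))\xi\big)\leq0.
\]
The $t_h$ are the matrix coefficients of the absolutely irreducible representation $\Ad\circ\tau$ for the vectors $N$ and $\xi$. They determine $(\tau,\xi)$ up to conjugacy, also to first order, because $N$ is determined by $\tau$. So their differentials span the cotangent space of the quotient. A function $t_h$ that vanishes at the point has zero differential there, so finitely many $h$ with $t_h<0$ suffice. For large $k$, the corresponding curves $\alpha_h$ are elliptic and the differentials of their traces span.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.C}]
By Lemma~\ref{l.ell}, it suffices to show that every $\rho\in\calE_P$ is good. Let $R$ be the rotation commuting with $\alpha$ that sends the fixed point $x$ of $\gamma_1$ to that of $\gamma_2$. As we rotate $P$, the point $x$ runs through $\partial\HH$ and $R$ does not change.

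A simple arc $w$ in $S\setminus P$ with endpoints on $\alpha$ extends to a simple arc joining the two punctures. This gives a pair of pants $P_w$ generated by $\gamma_1$ and $w\gamma_2w^{-1}$. These two elements have the same fixed point exactly when $wR$ fixes $x$. If $wR$ is hyperbolic, this happens at isolated points of the circle through $\rho$. The nearby points lie in $\calE_{P_w}$ and are good by Lemma~\ref{l.good}, and then so is $\rho$.

To find such a $w$, start with an arc $w_0$ running over one handle. If a curve $b$ crosses $w_0$ once, all the arcs $w_0b^j$ are simple. As $b$ is hyperbolic, the sequence $(\tr(w_0b^jR))_{j\in\mathbb Z}$ is unbounded or identically zero. We may replace $b$ by its band sum with any non-separating simple loop in a second handle. That handle is irreducible by Lemma~\ref{l.ell}, so the resulting matrices $b$ span $M_2(\RR)$. Hence $\tr(w_0bR)\neq0$ for some $b$, and some $w_0b^jR$ is hyperbolic.
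\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.D}]
If the action is ergodic, almost every orbit is dense in $\Xi_{e,s}$, and hence in its compactification. Conversely, a dense orbit of the compactification meets the open set $\Xi_{e,s}$ and is dense in it. This is impossible on a Fuchsian component. On an exceptional component, the sets $\{\inf_{\bar c}L_{\bar c}\geq t\}$ are closed and invariant. By \S\ref{s.exc}, for small $t>0$ such a set is proper and has non-empty interior. So no orbit is dense.
\end{proof}

\begin{thebibliography}{BIPP}

\bibitem[Bow]{Bow} B.~H. Bowditch, \emph{Markoff triples and quasifuchsian groups}, Proc. London Math. Soc. 77 (1998).

\bibitem[BIPP]{BIPP} M.~Burger, A.~Iozzi, A.~Parreau, M.~B. Pozzetti, \emph{The real spectrum compactification of character varieties}, arXiv preprint, 2023.

\bibitem[BIW]{BIW} M.~Burger, A.~Iozzi, A.~Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. 172 (2010).

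\bibitem[Bus]{Bus} P.~Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[CDF]{CDF} G.~Calsamiglia, B.~Deroin, S.~Francaviglia, \emph{Branched projective structures with Fuchsian holonomy}, Geom. Topol. 18 (2014).

\bibitem[Cor]{Cor} K.~Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992).

\bibitem[Dal]{Dal} F.~Dal'Bo, \emph{Geodesic and horocyclic trajectories}, Springer, 2011.

\bibitem[DT]{DT} B.~Deroin, N.~Tholozan, \emph{Holonomies of hyperbolic surfaces with one branch point}, arXiv:2610.42079.

\bibitem[Go88]{Go88} W.~M. Goldman, \emph{Topological components of spaces of representations}, Invent. Math. 93 (1988).

\bibitem[Go03]{Go03} W.~M. Goldman, \emph{The modular group action on real $\SL(2)$-characters of a one-holed torus}, Geom. Topol. 7 (2003).

\bibitem[Go06]{Go06} W.~M. Goldman, \emph{Mapping class group dynamics on surface group representations}, Proc. Sympos. Pure Math. 74 (2006).

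\bibitem[GX]{GX} W.~M. Goldman, E.~Z. Xia, \emph{Ergodicity of mapping class group actions on ${\rm SU}(2)$-character varieties}, in Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.

\bibitem[GKW]{GKW} F.~Gu\'eritaud, F.~Kassel, M.~Wolff, \emph{Compact anti-de Sitter $3$-manifolds and folded hyperbolic structures on surfaces}, Pacific J. Math. 275 (2015).

\bibitem[JR]{JR} V.~Joshi, I.~Ryu, \emph{From Bowditch's question to Goldman's conjecture for type-preserving representations}, arXiv:2609.02065.

\bibitem[Kas]{Kas} R.~M. Kashaev, \emph{Coordinates for the moduli space of flat $\PSL(2,\RR)$-connections}, Math. Res. Lett. 12 (2005).

\bibitem[KLS]{KLS} R.~P. Kent, C.~J. Leininger, S.~Schleimer, \emph{Trees and mapping class groups}, J. Reine Angew. Math. 637 (2009).

\bibitem[Lin]{Lin} Y.~Lin, \emph{Goldman's ergodicity conjecture and branched developing maps}, arXiv:2611.20374.

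\bibitem[MW1]{MW1} J.~March\'e, M.~Wolff, \emph{The modular action on $\PSL_2(\RR)$-characters in genus $2$}, Duke Math. J. 165 (2016).

\bibitem[MW2]{MW2} J.~March\'e, M.~Wolff, \emph{Six-point configurations in the hyperbolic plane and ergodicity of the mapping class group}, arXiv:1509.02290.

\bibitem[Mon]{Mon} G.~Mondello, \emph{Topology of representation spaces of surface groups in $\PSL_2(\RR)$ with assigned boundary monodromy and nonzero Euler number}, arXiv:1607.04634.

\bibitem[Ryu]{Ryu} I.~Ryu, \emph{On totally hyperbolic non-Fuchsian type-preserving representations}, arXiv:2511.13989.

\bibitem[RY]{RY} I.~Ryu, T.~Yang, \emph{Connected components of the space of type-preserving representations}, preprint, 2025.

\bibitem[SY]{SY} R.~Schoen, S.-T. Yau, \emph{Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. 110 (1979).

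\bibitem[Tan]{Tan} S.~P. Tan, \emph{Branched $\mathbb{CP}^1$-structures on surfaces with prescribed real holonomy}, Math. Ann. 300 (1994).

\bibitem[Wan]{Wan} X.~Wan, \emph{Ergodicity of the mapping class group action on components with small nonzero Euler number}, arXiv:2611.34353.

\bibitem[Wol]{Wol} M.~Wolff, \emph{Connected components of the compactification of representation spaces of surface groups}, Geom. Topol. 15 (2011).

\bibitem[Yan]{Yan} T.~Yang, \emph{On type-preserving representations of the four-punctured sphere group}, Geom. Topol. 20 (2016).

\end{thebibliography}

\end{document}
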